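# Kuramoto's synchronization transition: global dynamics and finite populations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Kuramoto's prediction for $N$ oscillators with Gaussian frequencies and uniformly random initial phases, at every coupling strength. The coherence reaches Kuramoto's value in time $O(\log N)$ and stays there up to time $N^{1-\eta}$. For the mean-field equation we prove convergence from every reflection-symmetric density and from all nearby densities, with no smallness or regularity assumption. The main tool is a maximum principle for the order parameter. For every even unimodal frequency density, we also show that Kuramoto's value asymptotically bounds the time-averaged coherence of all orbits. Below the threshold, the mean square coherence over infinite time is of order exactly $1/N$.

## 1. Introduction

The Kuramoto model with coupling $K>0$ is
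$$\dot\theta_j=\omega_j+K\,\mathrm{Im}(r_Ne^{-i\theta_j}),\qquad r_N=\frac1N\sum_{j=1}^Ne^{i\theta_j},\tag{1}$$
where the $\omega_j$ are independent with density $g$. Its mean-field limit is
$$\partial_tf+\partial_\theta\big((\omega+K\,\mathrm{Im}(re^{-i\theta}))f\big)=0,\qquad r=\iint e^{i\theta}f.\tag{2}$$

For even unimodal $g$, Kuramoto [K] predicted that $|r_N|$ settles at $r_\infty$, the largest root in $[0,1]$ of
$$Kr^2=\int g(\omega)\sqrt{(K^2r^2-\omega^2)_+}\,d\omega.\tag{3}$$
This root is zero for $K<K_c=2/(\pi g(0))$, corresponding to the incoherent state $f_{\rm inc}=g/2\pi$. For $K>K_c$ it is positive and corresponds to the partially locked state $f_s$. In that state the oscillators with $|\omega|\le Kr_\infty$ sit at $\arcsin(\omega/Kr_\infty)$ and the others drift.

Strogatz's survey [S] lists three problems: local stability of $f_s$, global convergence, and Kopell's problem of justifying the prediction for large finite $N$. Dietert, Fernandez and Gérard-Varet [DFG] solved the first. This paper concerns the other two.

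### Previous results

*Local theory.* The stability of $f_{\rm inc}$ and the bifurcation at $K_c$ are treated in [C, D1, FGG]. The spectrum of $f_s$ was computed in [MS], and its nonlinear stability was proved in [DFG, D2].

*Global theory.* Dietert [D1] proved damping of large finite-energy data for $K<2/\|\hat g\|_{L^1(\mathbb R_+)}$. This threshold equals $K_c$ when $\hat g\ge0$. For Cauchy frequencies, the Ott–Antonsen reduction [OA], justified in [DF], gives a solvable ODE. Morales and Poyato [MP] proved convergence to full locking for compactly supported $g$ and $K$ large depending on $|r(0)|$. I know of no global result for Gaussian $g$ and general $K>K_c$.

*Finite $N$.* The mean-field estimate of [L] loses a factor $e^{Ct}$, so it stops at times of order $\log N$. All-time results are known under sufficient conditions for locking [BW, HR, MP] and for identical oscillators [KL]. The $1/N$ expansions of the physics literature, such as [BC], are formal. For Vlasov-type systems, longer time scales near stable equilibria were reached in [CR].

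### New results

**Theorem 1 (finite populations).** Let $g$ be the standard Gaussian and let $K>0$. Let the initial phases be uniform, independent, and independent of the frequencies. There is $C=C(K)$ such that the following holds for every $\eta\in(0,1)$.

**(a)** In probability as $N\to\infty$,
$$\sup_{C\log N\le t\le N^{1-\eta}}\big||r_N(t)|-r_\infty\big|\to0 .$$
If $K\ne K_c$, then with probability tending to one, $\big||r_N(t)|-r_\infty\big|\le N^\eta\sqrt{t/N}$ for all $t\ge C\log N$.

**(b)** Let $K>K_c$, and define $\gamma>0$ by $\frac K2\int_0^\infty e^{-\gamma t-t^2/2}dt=1$. There are a deterministic function $\mathsf r$, with $\mathsf r(-\infty)=0$ and $\mathsf r(+\infty)=r_\infty$, and random times $\tau_N=\frac{\log N}{2\gamma}+O_{\mathbb P}(1)$, such that in probability
$$\sup_{0\le t\le N^{1-\eta}}\big||r_N(t)|-\mathsf r(t-\tau_N)\big|\to0 .$$

Let $\mathcal X$ be the set of probability densities with frequency marginal $g$, with the $L^1$ distance. Let $\mathcal S\subset\mathcal X$ consist of those satisfying $f(\theta,\omega)=f(2\phi-\theta,-\omega)$ for some $\phi$.

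**Theorem 2 (global convergence).** Let $g$ be the standard Gaussian and let $K>0$.

**(a)** Every solution of (2) starting in $\mathcal S$ converges weakly to $f_{\rm inc}$ or, if $K>K_c$, to a rotation of $f_s$.

**(b)** Let $K>K_c$. Let $\mathcal B\subset\mathcal X$ be the set of data whose solution approaches the circle of rotations of $f_s$ weakly. Let $\mathcal I$ be the set of data whose solution tends weakly to $f_{\rm inc}$. Then $\mathcal B$ and $\mathcal B\cup\mathcal I$ are open in $\mathcal X$, and $\mathcal B\cap\mathcal S$ is dense in $\mathcal S$.

In particular, every sufficiently small $L^1$ perturbation of incoherence either decays or synchronizes.

**Theorem 3 (all orbits, all times).** Write $\bar r_{N,T}^{\,2}=\frac1T\int_0^T|r_N|^2dt$.

**(a)** For every even unimodal $g$ and every $K>0$, almost surely
$$\limsup_{N,T\to\infty}\ \sup_{\theta(0)}\ \bar r_{N,T}\le r_\infty .$$

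**(b)** Let $g$ be any density with $\frac\pi2K\|g\|_\infty<1$. There are $C=C(K,g)$ and random variables $X_N$, depending only on the frequencies, with $\mathbb EX_N\le C$ and
$$\bar r_{N,T}^{\,2}\le \frac CT+\frac{X_N}N\qquad\text{for all }T>0\text{ and all initial phases.}$$
Conversely, $\liminf_{T\to\infty}\bar r_{N,T}^{\,2}\ge1/N$ for almost all initial phases.

**(c)** Under the hypothesis of (b), every measure solution of (2) with marginal $g$ satisfies
$$\int_0^\infty|r|^2dt\le\frac{2\log2}{K(1-\frac\pi2K\|g\|_\infty)},$$
and every solution starting in $\mathcal X$ tends weakly to $f_{\rm inc}$.

For even unimodal $g$, the hypothesis of (b) and (c) is exactly $K<K_c$.

**What is not proved.** Theorems 1 and 2 use the Gaussian law. For $K>K_c$, convergence from arbitrary non-symmetric data remains open, as does a lower bound on $|r_N|$ beyond times $N^{1-\eta}$.

In Sections 2–6, $g$ is Gaussian and constants may depend on $K$.

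## 2. A closed equation for the order parameter

Put $q=Kr/2$. Then $z=e^{i\theta}$ solves the Riccati equation
$$\dot z=-\lambda z+q-\bar qz^2\tag{4}$$
with $\lambda=-i\omega$. Following [OA], we let $\lambda$ range over $\mathbb H=\{\mathrm{Re}\,\lambda>0\}$ and its boundary.

Let $q:\mathbb R\to\mathbb C$ be bounded and measurable, and let $\Phi^\lambda_{t,s}$ be the flow of (4). With $\sigma=\mathrm{Re}\,\lambda$,
$$\tfrac d{dt}(1-|z|^2)=2\sigma|z|^2-2\,\mathrm{Re}(\bar qz)(1-|z|^2).\tag{5}$$
So the forward flow preserves the closed unit disc. It is holomorphic in $\lambda$ and in the initial point $\xi$.

**Lemma 1.** For $\sigma>0$, $|\xi|\le1$ and $t\ge s$, we have $|\partial_\xi\Phi^\lambda_{t,s}(\xi)|\le Ce^{-\sigma(t-s)}$, where $C=C(\sigma,\|q\|_\infty)$.

*Proof.* The derivative equals $\exp(-\int_s^t(\lambda+2\bar qz))$. By (5), $1-|z|^2\ge c>0$ from time $s+1$ on. Also by (5), $-2\,\mathrm{Re}(\bar qz)\le\frac d{dt}\log(1-|z|^2)$. ∎

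Hence (4) has a unique solution $z[q](t,\lambda)$ that stays in the closed disc for all past times. It is holomorphic in $\lambda\in\mathbb H$ and depends only on the past of $q$. Differentiating along the segment from $p$ to $q$ and using Lemma 1 gives
$$|z[q]-z[p]|(t,\lambda)\le C\int_{-\infty}^te^{-\sigma(t-s)}|q-p|(s)\,ds.\tag{6}$$

Define
$$\langle F\rangle=\frac1{i\sqrt{2\pi}}\int_{\mathrm{Re}\,\lambda=1}F(\lambda)e^{\lambda^2/2}d\lambda,\qquad \mathcal T[q](t)=\frac K2\langle z[q](t,\cdot)\rangle .$$
If $F$ is bounded, holomorphic on $\mathbb H$ and continuous up to the boundary, then $\langle F\rangle=\int F(-i\omega)g(\omega)d\omega$. The map $\mathcal T$ commutes with time translations, rotations and complex conjugation.

A *field* is a measurable $q$ with $|q|\le K/2$. Its *defect* is $e=q-\mathcal T[q]$, and it is *exact* if $e=0$. The field of a solution of (1) or (2) is $K/2$ times its order parameter, extended by zero to $t<0$.

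By (4), the functions $\mathcal T[q]$ are uniformly Lipschitz in $t$. Together with (6), this gives:

**Compactness.** A sequence of fields whose defects tend to zero locally uniformly has a subsequence converging locally uniformly to an exact field.

For a constant $q=M>0$, the function $z[q]$ equals
$$z_M(\lambda)=\frac{2M}{\lambda+\kappa},\qquad\kappa=\sqrt{\lambda^2+4M^2}.$$
It satisfies $\lambda z_M=M(1-z_M^2)$ and $\kappa=\lambda+2Mz_M=M(z_M+z_M^{-1})$. Also $\mathrm{Re}\,\kappa\ge\mathrm{Re}\,\lambda$. From its boundary values,
$$\mathcal T[M]=KM\int_{-1}^1\sqrt{1-x^2}\,g(2Mx)\,dx.\tag{7}$$
The ratio $\mathcal T[M]/M$ starts at $K/K_c$ and has negative derivative for $M>0$. So $\mathcal T$ has a positive constant fixed point exactly when $K>K_c$, namely $M_*=Kr_\infty/2$. For $\ell\ge0$ we have $\int e^{i\ell\theta}f_s(d\theta,\omega)=z_{M_*}(-i\omega)^\ell g(\omega)$ [DFG, Appendix A].

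**Lemma 2.** Let $f_0\in\mathcal X$ and $t_n\to\infty$.

(a) If $f_0^n\to f_0$ in $\mathcal X$, the defects of the corresponding solutions satisfy $e_n(t_n)\to0$.

(b) Suppose $q(t_n+\cdot)$ converges locally uniformly to $0$, respectively to $M_*e^{i\phi}$. Then $f(t_n)$ converges weakly to $f_{\rm inc}$, respectively to the rotation of $f_s$ by $\phi$.

*Proof.* Let $F_n(\theta,\lambda)$ be uniformly bounded, holomorphic in $\lambda\in\mathbb H$ and continuous up to the boundary. Suppose $F_n\to0$ pointwise for $\lambda\in\mathbb H$. Then
$$\iint F_n(\theta,-i\omega)h(\theta,\omega)\,d\theta\,d\omega\to0\qquad\text{for every }h\in L^1 .$$
Indeed, convolving $h$ in $\omega$ with the Poisson kernel $P_\sigma(\omega)=\sigma/(\pi(\sigma^2+\omega^2))$ changes it little in $L^1$ when $\sigma$ is small. The convolution amounts to replacing $-i\omega$ by $\sigma-i\omega$, where dominated convergence applies.

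For (a), take $h=f_0$ and $F_n=\Phi^\lambda_{t_n,0}(e^{i\theta})-\Phi^\lambda_{t_n,0}(0)$, using the flow of the $n$-th solution, and apply Lemma 1.

For (b), take $h=\varphi(\omega)f_0$ with $\varphi$ bounded, and $F_n=\Phi^\lambda_{t_n,0}(e^{i\theta})^\ell-(e^{i\phi}z_M)^\ell$. Here $M$ is $0$ or $M_*$, and $z_0=0$. Apply Lemma 1 and (6). ∎

Part (b) does not use that $g$ is Gaussian.

## 3. The maximum principle

Let $\mathcal C$ be the set of holomorphic functions $F$ on $\mathbb H$ for which $x\mapsto F(\sqrt x)$ is completely monotone on $(0,\infty)$.

We use standard facts from [SSV]. Completely monotone functions are closed under sums, products, positive mixtures and pointwise limits. If $\psi>0$ has a completely monotone derivative, then $1/\psi$ and $e^{-s\psi}$, $s\ge0$, are completely monotone. Consequently $z_M\in\mathcal C$ and $e^{-s\kappa}\in\mathcal C$.

**Lemma 3.** (a) If $z$ is holomorphic on $\mathbb H$, real on $(0,\infty)$, and $|z|\le1$, then $(1\pm z^2)/\lambda\in\mathcal C$.

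(b) If $F\in\mathcal C$ is bounded on $\mathrm{Re}\,\lambda\ge1$, then $\langle\lambda F\rangle\ge0$.

(c) $\langle\lambda e^{-s\kappa}\rangle=e^{-2M^2}se^{-s^2/2}$.

*Proof.* (a) For $\lambda>0$, Poisson's formula gives
$$\frac{1\pm z(\lambda)^2}\lambda=\frac1\pi\int\frac{\mathrm{Re}(1\pm z(i\nu)^2)}{\lambda^2+\nu^2}\,d\nu ,$$
and the numerator is nonnegative.

(b) Put $\tilde F(x)=F(\sqrt x)$. Closing the contour to the right,
$$\frac1{2\pi i}\int_{\mathrm{Re}\,\lambda=1}\frac{2\lambda F(\lambda)\,d\lambda}{(1-\lambda^2/2n)^{n+1}}=\frac{(2n)^{n+1}}{n!}(-1)^n\tilde F^{(n)}(2n)\ge0 .$$
Let $n\to\infty$. Dominated convergence applies because $|1-\lambda^2/2n|\ge1+((\mathrm{Im}\,\lambda)^2-1)/2n$ on the contour.

(c) Change variables to $\kappa$, using $\lambda\,d\lambda=\kappa\,d\kappa$ and $\lambda^2=\kappa^2-4M^2$. Straighten the contour, and differentiate the identity $\langle e^{-s\lambda}\rangle=e^{-s^2/2}$ in $s$. ∎

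**Proposition 4 (maximum principle).** Let $q$ be a real continuous field with $|q|\le M=q(0)$ on $(-\infty,0]$, where $M>0$. Then
$$\frac d{dt}\mathcal T[q](0)\ \ge\ \frac K2e^{-2M^2}\int_0^\infty se^{-s^2/2}\big(M-q(-s)\big)\,ds .$$

*Proof.* Write $z=z[q]$ and set
$$\zeta=\frac{z_M-z}{1-z_Mz}.$$
Then $\dot\zeta/(1-\zeta^2)=-\dot z/(1-z^2)$, and
$$\frac z{1-z^2}=\frac{(z_M-\zeta)(1-z_M\zeta)}{(1-z_M^2)(1-\zeta^2)} .$$
Since $\dot z=q(1-z^2)-\lambda z$, it follows that
$$\dot\zeta=-\kappa\zeta+(M-q)+(M+q)\zeta^2 .$$
Both coefficients $M\pm q$ are nonnegative for $t\le0$. For such $t$, define $\zeta_0=0$ and
$$\zeta_{n+1}(t)=\int_{-\infty}^te^{-\kappa(t-s)}\big[(M-q)+(M+q)\zeta_n^2\big](s)\,ds .$$

For real $\lambda>0$, these iterates increase and are at most $2M/\kappa<1$. Each is completely monotone in $\lambda^2$. Their limit corresponds to a solution of (4) in the disc, so it equals $\zeta$ by uniqueness. Thus $\zeta\in\mathcal C$, and the integral equation shows that $\zeta-\zeta_1\in\mathcal C$ as well.

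At $t=0$ we have $\dot z=M(1-z^2)-\lambda z$, and
$$M(1-z^2)-\lambda z=\frac M{z_M}(z_M-z)(1+z_Mz)=\zeta\,\big(\lambda+Mz_M(1-z^2)\big).$$
Therefore $\dot z(0)=\lambda\zeta_1+\lambda F$, where
$$F=(\zeta-\zeta_1)+Mz_M\,\zeta\,\frac{1-z^2}\lambda .$$
By Lemma 3(a), $F\in\mathcal C$, and $F$ is bounded on $\mathrm{Re}\,\lambda\ge1$. Lemma 3(b) gives $\langle\dot z(0)\rangle\ge\langle\lambda\zeta_1(0)\rangle$. Lemma 3(c) evaluates the right side. ∎

An exact field is $C^1$, and its derivative vanishes at an extremum. Applying Proposition 4 to $\pm q$ gives:

**Corollary 5.** If a real exact field attains $\sup_{\mathbb R}|q|$ at $t_0$, then it is constant on $(-\infty,t_0]$.

## 4. Local analysis with a defect

Fields are now complex. We need local statements that tolerate a defect which does not decay.

We use a standard fact on Volterra equations [GLS].

**(R)** Let $k$ be continuous on $[0,\infty)$ with $|k(t)|\le Ce^{-t}$, and let $\hat k$ be its Laplace transform. Suppose $1-\hat k$ has in $\mathrm{Re}\,s\ge0$ either no zero, or exactly one zero $s_0$, which is simple. Then $y=k*y+h$ on $[0,\infty)$ is solved by $y=h+\rho*h$, where
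$$\rho(t)=ae^{s_0t}+O(e^{-\beta t})$$
for some $\beta\in(0,\frac14)$. Here $a=0$ in the first case and $a\neq0$ in the second.

This follows by writing $\hat\rho=\hat k+\hat k^2/(1-\hat k)$ and shifting the inversion contour in the second term.

### Near incoherence

From now on let $k(t)=\frac K2e^{-t^2/2}\mathbf 1_{t\ge0}$, so that $\int k=K/K_c$. Duhamel's formula and (6) give $\mathcal T[q]=k*q+\mathcal N[q]$, with $\mathcal N[0]=0$. If $|p|,|q|\le M$ up to time $t$, then
$$|\mathcal N[q]-\mathcal N[p]|(t)\le CM^2\int_{-\infty}^te^{-(t-s)/2}|q-p|(s)\,ds.\tag{8}$$

For $\mathrm{Re}\,s\ge0$, the function $e^{-t\,\mathrm{Re}\,s}k(t)$ decreases strictly on $[0,\infty)$. Hence $\hat k(s)$ is real only when $s$ is real. So for $K>K_c$, (R) applies with $s_0=\gamma$.

**Lemma 6.** Let $K>K_c$. There is $\delta_0>0$ with the following properties.

(a) An exact field bounded by $\delta_0$ on $(-\infty,0]$ is determined by its value at $0$, and it tends to $0$ at $-\infty$.

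(b) An exact field bounded by $\delta_0$ on $\mathbb R$ vanishes.

*Proof.* Let $y$ be a bounded solution of $y=k*y+h$ on $(-\infty,t_1]$. Apply (R) from an initial time $t_0$, treating the earlier past as an additional forcing $O(e^{-(t-t_0)})$. Subtract $e^{\gamma(t-t_1)}$ times the formula at $t_1$ from the formula at $t$, and let $t_0\to-\infty$. This yields
$$|y(t)-e^{\gamma(t-t_1)}y(t_1)|\le C\sup_{s\le t_1}|h(s)|\qquad(t\le t_1).\tag{9}$$

Apply (9) to the difference of two fields as in (a), with $t_1=0$. By (8), $\sup_{t\le0}|y|\le C\delta_0^2\sup_{t\le0}|y|$. So the fields agree for $t\le0$ if $\delta_0$ is small. They agree afterwards by (6) and Gronwall's lemma.

Now take $y=q$. Letting $t\to-\infty$ and then $t_1\to-\infty$ gives $\limsup_{t\to-\infty}|q|\le C\delta_0^2\limsup_{t\to-\infty}|q|$, which completes (a). Letting $t_1\to+\infty$ gives (b). ∎

### Near the partially locked circle

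For $K>K_c$, define
$$\|y\|_t=\sup_{s\le t}e^{-(t-s)/4}|y(s)|,\qquad d(t)=\min_\phi\|q-M_*e^{i\phi}\|_t .$$
The next lemma is a version of the stability theorem of [DFG] with forcing.

**Lemma 7.** There are $\varepsilon_0,c,C>0$ with the following property. If $d(t_0)\le\varepsilon_0$ and $|e|\le\varepsilon\le\varepsilon_0$ on $[t_0,t_1]$, then
$$d(t)\le C\big(e^{-c(t-t_0)}d(t_0)+\varepsilon\big)\quad\text{on }[t_0,t_1].$$
If moreover $t_1=\infty$ and $e(t)\to0$, then $d(t)\to0$.

*Proof.* Translate and rotate so that $t_0=0$ and the optimal $\phi$ is $0$. Write $M=M_*$, $y=q-M=y_1+iy_2$ and $\Delta=z[q]-z_M$. Then
$$\dot\Delta=-\kappa\Delta+y-\bar yz_M^2-M\Delta^2-\bar y\Delta(z[q]+z_M).$$
By (6), $|\Delta(t)|\le C\|y\|_t$ on $\mathrm{Re}\,\lambda=1$. Hence
$$\mathcal T[q]=M+k_1*y_1+ik_2*y_2+O(\|y\|_t^2),\qquad k_{1,2}(t)=\tfrac K2\langle(1\mp z_M^2)e^{-\kappa t}\rangle\mathbf 1_{t\ge0}.$$

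Both kernels are $O(e^{-t})$, and both are nonnegative by Lemma 3. Testing on constants and using (7),
$$\int k_1=\tfrac d{dM}\mathcal T[M]<1,\qquad \int k_2=\mathcal T[M]/M=1 .$$
So (R) applies to $k_1$ with no zero, and to $k_2$ with $s_0=0$.

Fix $L>0$ and write $d_0=d(0)$. By (6) and Gronwall's lemma, $\|y\|_t\le C_L(d_0+\varepsilon)$ on $[0,L]$. The times before $0$ contribute a forcing $O(d_0e^{-t})$ to the linear equations. Thus (R) gives, on $[0,L]$,
$$y(t)=i\alpha+O(d_0e^{-\beta t})+O_L(\varepsilon+d_0^2).$$
Here $\alpha=O(d_0)$ is real, and only the last constant depends on $L$. Taking $\phi=\alpha/M$, we obtain
$$d(L)\le Ce^{-\beta L}d_0+C_L(\varepsilon+d_0^2).$$
Choose $L$ large. For small $d_0$ this gives $d(L)\le\frac12d_0+C_L\varepsilon$. Iterating over consecutive windows, with $\varepsilon$ the supremum of $|e|$ on each window, proves both claims. ∎

## 5. Global dynamics

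**Proposition 8.** A real field whose defect tends to $0$ at $+\infty$ converges at $+\infty$ to $0$ or, if $K>K_c$, to $\pm M_*$.

*Proof.* Suppose $M=\limsup_{t\to\infty}|q|>0$, and choose $t_n\to\infty$ with $|q(t_n)|\to M$. By compactness, a subsequence of $q(t_n+\cdot)$ converges to a real exact field $p$ with $|p|\le M=|p(0)|$.

By Corollary 5, $p$ is constant on $(-\infty,0]$. Hence $K>K_c$, $M=M_*$, and $d(t_n)\to0$ along the subsequence. Lemma 7 gives $d(t)\to0$. Since $q$ is real, it converges to $M_*$ or to $-M_*$. ∎

The next proposition says that there is only one way to leave incoherence. It assumes no symmetry.

**Proposition 9.** Let $K>K_c$ and $0<\delta\le\delta_0$. Let $q_n$ be fields whose defects tend to $0$ locally uniformly. Suppose $q_n(0)=\delta$ and $|q_n|\le\delta$ on $[-L_n,0]$, where $L_n\to\infty$. Then $q_n$ converges locally uniformly to a real exact field $Q$ depending only on $K$ and $\delta$. It satisfies $Q(-\infty)=0$ and $Q(+\infty)\in\{\pm M_*\}$.

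*Proof.* Any subsequential limit $Q$ is exact, is bounded by $\delta$ on $(-\infty,0]$, and has $Q(0)=\delta$. By Lemma 6(a), it is unique and $Q(-\infty)=0$. Its conjugate has the same properties, so $Q$ is real.

If $Q(+\infty)=0$, then $|Q|$ attains a positive maximum. Corollary 5 then contradicts $Q(-\infty)=0$. Proposition 8 leaves only $Q(+\infty)=\pm M_*$. ∎

### Proof of Theorem 2

**Convergence.** Rotate so that the axis of symmetry is $\phi=0$. The flow preserves the symmetry, so $q$ is real. Part (a) follows from Lemma 2 and Proposition 8.

**Openness.** Let $K>K_c$. On bounded time intervals, solutions depend continuously on their data in the weak topology [L]. With Lemma 2(b), this shows that a datum lies in $\mathcal B$ exactly when $d(t)\to0$. Similarly, it lies in $\mathcal I$ exactly when $q(t)\to0$. Lemmas 2(a) and 7 then show that $\mathcal B$ is open.

*Claim.* Let $f_0\in\mathcal I$ and $0<\delta\le\delta_0$. Choose $T>0$ with $|q|<\delta$ on $[T,\infty)$. Then every datum close enough to $f_0$ either lies in $\mathcal B$ or also satisfies $|q|<\delta$ on $[T,\infty)$.

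Suppose instead that data $f_0^n\notin\mathcal B$ converge to $f_0$, and that $|q_n|$ reaches $\delta$ at a first time $\tau_n>T$. Continuous dependence forces $\tau_n\to\infty$. By Lemma 2(a), Proposition 9 applies to rotations of $q_n(\tau_n+\cdot)$. So $d_n(\tau_n+L)\le\varepsilon_0$ for a fixed large $L$ and all large $n$. Lemma 7 gives $f^n_0\in\mathcal B$, a contradiction. This proves the claim.

In the second alternative of the claim, compactness and Lemma 6(b) give $q\to0$. Thus $\mathcal B\cup\mathcal I$ is open.

**Density.** Let $\mathcal A$ be the set of data with axis $0$ of the form $g(\omega)p(\theta,\omega)$, where $p$ is bounded and holomorphic in $\omega$ on $|\mathrm{Im}\,\omega|<2$. This set is convex. It is dense among the data with axis $0$: convolve $p$ with a Fejér kernel in $\theta$ and a narrow Gaussian in $\omega$.

Let $C_0$ be the space of real continuous functions on $[0,\infty)$ tending to zero. For $f\in\mathcal A$ and $q\in C_0$, put
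$$\mathcal F(q,f)(t)=q(t)-\frac K2\iint\Phi^{1-i\omega}_{t,0}(e^{i\theta})\,f(\theta,\omega+i)\,d\theta\,d\omega .$$
Then $\mathcal F(q,f)\in C_0$. By a contour shift, it vanishes exactly when $q$ is the field of the solution starting at $f$.

The map $\mathcal F$ is real-analytic in $q$. Indeed, Duhamel's formula for (4) is a polynomial equation in the space of bounded continuous functions of $(t,\theta,\omega)$, and its linearization is invertible by Lemma 1.

We have $D_q\mathcal F=I-V$, where $V$ is a Volterra operator with a continuous kernel of size $O(e^{-(t-s)})$. This kernel tends to $k(t-s)$ as $s\to\infty$ with $t-s$ fixed. So $V$ differs from convolution by $k$ by a compact operator. By (R), the map $y\mapsto y-k*y$ is injective on $C_0$, with range
$$\Big\{h\in C_0:\int_0^\infty e^{-\gamma t}h(t)\,dt=0\Big\}.\tag{10}$$
Thus $I-V$ is Fredholm. It is injective by Gronwall's lemma, so it has a bounded left inverse.

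Let $f^s$, $0\le s\le1$, be a segment in $\mathcal A$, with fields $q^s$. The set $Z=\{s:f^s\in\mathcal I\}$ is closed, by part (a) and the openness of $\mathcal B$. Fix $s_0\in Z$, and let $\Pi$ be the left inverse at $(q^{s_0},f^{s_0})$. The implicit function theorem gives a locally unique solution $\tilde q^s$ of $\Pi\mathcal F(\tilde q^s,f^s)=0$, analytic in $s$.

The claim, with $\delta$ arbitrarily small, shows that $q^s\to q^{s_0}$ in $C_0$ as $s\to s_0$ within $Z$. So near $s_0$, the set $Z$ is the zero set of the analytic map $s\mapsto\mathcal F(\tilde q^s,f^s)$. Consequently $Z$ is either finite or all of $[0,1]$.

For $f^s=(1+s\cos\theta)g/2\pi$, the second case is impossible. Differentiating at $s=0$ would give $y\in C_0$ with $y-k*y=\frac K4e^{-t^2/2}$, contradicting (10). Hence $\mathcal A$ contains a point of $\mathcal B$. On the segment joining it to any other point of $\mathcal A$, all but finitely many data lie in $\mathcal B$. ∎

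## 6. Finite populations

Let $q=Kr_N/2$, under the hypotheses of Theorem 1. We estimate its defect directly, without comparing it to a mean-field trajectory. The method is bracketing, from the theory of empirical processes.

**Proposition 10.** For each $\eta>0$, with probability tending to one,
$$|e(t)|\le N^\eta\sqrt{(1+t)/N}\qquad\text{for all }0\le t\le N .$$

*Proof.* Fix an integer $m>2/\eta$. With probability tending to one, $\frac1N\sum_j(1+|\omega_j|)^m$ is bounded by a constant. On this event, induction in (4) gives
$$|\partial_t^ne^{i\theta_j}|\le C(1+|\omega_j|)^n,\qquad |\partial_t^nq|\le C\qquad(n\le m,\ t\ge0).$$

For an integer $1\le T\le N$, consider all fields on $[0,T]$ obeying these derivative bounds, extended by zero to $t<0$. This class has a deterministic $N^{-2}$-net in the supremum norm with at most $\exp(CTN^{2/m}\log N)$ elements. To construct it, record the derivatives of order less than $m$, to precision $cN^{-2}$, on a grid of spacing $cN^{-2/m}$.

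For $p$ in the net, let $\Theta^p_j(t;\omega)\in\mathbb R$ solve $\dot\Theta=\omega+2\,\mathrm{Im}(pe^{-i\Theta})$ with $\Theta(0)=\theta_j(0)$. The mean value property in the initial point gives
$$\tfrac K2\,\mathbb E\,e^{i\Theta_j^p(t;\omega_j)}=\mathcal T[p](t).$$

Suppose $|q-p|\le N^{-2}$ on $[0,T]$. By comparison for scalar ODEs, both $\theta_j(t)$ and $\Theta_j^p(t;\omega_j)$ lie between the two values $\Theta_j^p(t;\omega_j\pm2N^{-2})$. Thus
$$|e^{i\theta_j(t)}-e^{i\Theta^p_j(t;\omega_j)}|\le B_j^p(t):=\min\big\{2,\ \Theta^p_j(t;\omega_j+2N^{-2})-\Theta^p_j(t;\omega_j-2N^{-2})\big\}.$$
We have $|\Theta_j^p(t;\omega)-\theta_j(0)-\omega t|\le Kt$. Shifting the integration variable $\omega$ therefore gives
$$\mathbb EB_j^p(t)\le4N^{-2}t(1+K\|g'\|_1)\le C/N .$$

For fixed $p$ and $t$, the variables $e^{i\Theta^p_j(t;\omega_j)}$ are bounded and i.i.d., and so are the $B^p_j(t)$. By Hoeffding's inequality, each of the two empirical means is within $N^{\eta/2}\sqrt{T/N}$ of its expectation, except with probability $Ce^{-cN^\eta T}$.

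Since $\eta>2/m$, we may take a union bound over $T$, over the net, and over $t\in N^{-1}\mathbb Z\cap[0,T]$. Using (6) to replace $\mathcal T[p]$ by $\mathcal T[q]$, we get $|e(t)|\le CN^{\eta/2}\sqrt{T/N}$ on this grid. The defect is uniformly Lipschitz on $[0,\infty)$, so the bound holds on all of $[0,T]$. Take $T=\max(1,\lceil t\rceil)$. ∎

### Proof of Theorem 1 for $K\le K_c$

We claim that if $M$ is small and $|q|\le M$ up to time $t$, then
$$|\mathcal T[q](t)|\le M-cM^\alpha,\tag{11}$$
where $\alpha=1$ for $K<K_c$ and $\alpha=3$ for $K=K_c$. The first case follows from (8).

For $K=K_c$, translate and rotate so that $t=0$ and $\mathcal T[q](0)\ge0$. Write $q=Mp$ and $J=\int_0^\infty k(s)(1-\mathrm{Re}\,p(-s))\,ds$. By (7) and (8),
$$\mathcal T[q](0)\le M-\tfrac12M^3+O(M^5)-MJ+CM^3\int_0^\infty e^{-s/2}|1-p(-s)|\,ds .$$
Since $|1-p|^2\le2(1-\mathrm{Re}\,p)$, the last term is at most $M^3/4$ when $J$ is below a fixed constant. Otherwise $-MJ$ dominates it for small $M$. This proves (11).

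Apply (11) with $M=M(t)=\sup_{s\le t}|q(s)|$. As long as $M(t)$ is small, we get $cM(t)^\alpha\le\sup_{s\le t}|e(s)|$. The function $M(t)$ is continuous for $t\ge0$, and $M(0)=|e(0)|$. By Proposition 10, applied with a smaller exponent, the inequality persists up to time $N^{1-\eta}$. This gives (a), since the quantitative bound is trivial for $t\ge N^{1-2\eta}$. ∎

### Proof of Theorem 1 for $K>K_c$

Put $u(t)=N^{-1/2}e^{\gamma t}$ and $t_N=\log N/(2\gamma)$. We first follow the initial fluctuation by a bootstrap of Guo–Strauss type [GS].

**Lemma 11.** For each $\varepsilon>0$ there is $B$ such that the following holds for every sufficiently small $u_0>0$. Define $t_1$ by $u(t_1)=u_0$. With probability at least $1-\varepsilon-o(1)$,
$$|q|\le Bu\ \text{ on }[0,t_1],\qquad |q(t_1)|\ge u_0/B .$$

*Proof.* Let $\vartheta_j(t)=\theta_j(0)+\omega_jt$ and $I(t)=\int_0^t|q|$, so that $|\theta_j-\vartheta_j|\le2I$. Duhamel's formula reads
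$$e^{i\theta_j(t)}=e^{i\vartheta_j(t)}+\int_0^te^{i\omega_j(t-s)}\big(q-\bar qe^{2i\theta_j}\big)(s)\,ds .$$

Consider the centred processes $\frac1N\sum_je^{i\omega_jv}-e^{-v^2/2}$ and $\frac1N\sum_je^{2i\theta_j(0)+i\omega_jv}$. They and their $v$-derivatives have variance $O(1/N)$. By Sobolev's inequality, with probability tending to one, both are at most $N^{-1/3}$ in modulus on $[0,2t_N]$. Therefore, on $[0,t_N]$,
$$q=k*q+N^{-1/2}\xi+h,\qquad \xi=\frac K{2\sqrt N}\sum_je^{i\vartheta_j},\qquad |h|\le C(N^{-1/3}I+I^2).$$

The second moments of $\xi(t)$ and $\xi'(t)$ are bounded. So the variables $\Lambda_N=\sup_{t\ge0}e^{-\gamma t/2}|\xi(t)|$ are tight. By (R), the solution with $h=0$ is
$$q_{\rm lin}=u\,\big(\chi_N+O(\Lambda_Ne^{-\gamma t/2})\big),\qquad\chi_N=\frac{aK}{2\sqrt N}\sum_j\frac{e^{i\theta_j(0)}}{\gamma-i\omega_j}.$$
The variables $\chi_N$ converge in law to a nondegenerate complex Gaussian. We can therefore choose $B\ge2$ so that, with the required probability, $|q_{\rm lin}|\le Bu/2$ everywhere and $|q_{\rm lin}(t_1)|\ge2u_0/B$.

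As long as $|q|\le Bu$, (R) gives
$$|q-q_{\rm lin}|\le C_B\big(N^{-1/3}(1+t)+u\big)u .$$
For small $u_0$ and large $N$, the right side is less than $u/B$ on $[0,t_1]$. This closes the bootstrap and proves both bounds. ∎

Take $u_0<\delta_0/B$, and let $\tau_N$ be the first time at which $|q|=\delta_0$. Consider any sequence of realizations, with $N\to\infty$, lying in the events of Lemma 11 and of Proposition 10 with exponent $\eta/4$.

Then $\tau_N>t_1$. Moreover $\tau_N-t_1$ is bounded. Otherwise a subsequence of $q(t_1+\cdot)$ would converge to a nonzero exact field bounded by $\delta_0$, contradicting Lemma 6(b). Since the sequence and $\varepsilon$ are arbitrary, $\tau_N-t_N$ is tight.

By Proposition 9, suitable rotations of $q(\tau_N+\cdot)$ converge locally uniformly to $Q$. Put $\mathsf r=2|Q|/K$. It remains to control times far from $\tau_N$. Let $L$ be large.

For $t\le\tau_N-L$, Lemma 11 gives $|q(t)|\le C_\varepsilon e^{-\gamma L}$.

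For $\tau_N+L\le t\le N^{1-\eta}$, Lemma 7 gives
$$d(t)\le C\Big(e^{-c(t-\tau_N-L)}d(\tau_N+L)+N^{\eta/4}\sqrt{(1+t)/N}\Big),$$
and $\limsup_Nd(\tau_N+L)\to0$ as $L\to\infty$. This proves (b).

For $t\ge(\frac1{2\gamma}+\frac1c)\log N$, the first term on the right is $O(1/N)$. This proves (a), the quantitative bound being again trivial for $t\ge N^{1-2\eta}$. ∎

## 7. Kuramoto's equation as an inequality

In this section $g$ is arbitrary. Write $h^*$ for the symmetric decreasing rearrangement of $h$.

**Proposition 12.** Take any frequencies, any solution of (1), any $T>0$ and any numbers $\sigma_j>0$. Put
$$\tilde g=\frac1N\sum_jP_{\sigma_j}(\cdot-\omega_j),\qquad\bar\sigma=\frac1N\sum_j\sigma_j,\qquad \bar r=\bar r_{N,T}.$$
Then
$$K\bar r^2\le\int\tilde g^*(\omega)\sqrt{(K^2\bar r^2-\omega^2)_+}\,d\omega+\bar\sigma+\frac{2\log2}T.\tag{12}$$
The same holds for measure solutions of (2), with $\tilde g=P_\sigma*g$ and $\bar\sigma=\sigma$.

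*Proof.* Let $M=K\bar r/2$, which we may assume positive. For $\lambda\in\mathbb H$, solve backwards in time
$$\dot v=\lambda v-q+\bar qv^2,\qquad v(T)=0,$$
and put $w(\lambda)=\frac1T\int_0^T\bar qv\,dt$.

In reversed time this is equation (4). So $|v|<1$, and (5) gives $\mathrm{Re}\,w>0$. The Cauchy–Schwarz inequality gives $|w|<M$. Duhamel's formula gives $\lambda w(\lambda)\to M^2$ as $\lambda\to+\infty$.

*Step 1.* For $z=e^{i\theta_j}$ and $\lambda=\sigma_j+i\omega_j$, a direct computation gives
$$\frac d{dt}\log|1+z\bar v|=\sigma_j\,\mathrm{Re}\frac{z\bar v}{1+z\bar v}+\mathrm{Re}(\bar qv)-\mathrm{Re}(\bar qz).$$
The first term on the right is at most $\sigma_j/2$. Integrate in time and average over $j$ to get
$$\frac K2\bar r^2\le\frac1N\sum_j\mathrm{Re}\,w(\sigma_j+i\omega_j)+\frac{\bar\sigma}2+\frac{\log2}T.\tag{13}$$

*Step 2.* We use subordination, in the spirit of Littlewood. The function $\psi=M^2/w-w$ maps $\mathbb H$ to $\mathbb H$. It satisfies $\psi(\lambda)/\lambda\to1$ as $\lambda\to+\infty$, and $w=Mz_M\circ\psi$.

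The boundary values of $\mathrm{Re}(Mz_M)$ are $h_0(\nu)=\frac12\sqrt{(4M^2-\nu^2)_+}$. Hence, for $\epsilon>0$,
$$\mathrm{Re}\,w(\epsilon+i\omega)=\int p(\omega,\nu)h_0(\nu)\,d\nu,\qquad p(\omega,\nu)=\frac1\pi\mathrm{Re}\frac1{\psi(\epsilon+i\omega)-i\nu}.$$
Clearly $p\ge0$ and $\int p\,d\nu=1$. Also $\int p\,d\omega=1$. This follows from the Herglotz representation, because $1/(\psi-i\nu)$ has positive real part and is asymptotic to $1/\lambda$.

For a set $E$ of finite measure, the function $\int_Ep(\omega,\cdot)\,d\omega$ therefore takes values in $[0,1]$ and has integral $|E|$. It follows that
$$\int_E\mathrm{Re}\,w(\epsilon+i\omega)\,d\omega\le\int_{-|E|/2}^{|E|/2}h_0 .$$
Integrating over the level sets of $\tilde g$ gives
$$\frac1N\sum_j\mathrm{Re}\,w(\epsilon+\sigma_j+i\omega_j)=\int\tilde g(\omega)\,\mathrm{Re}\,w(\epsilon+i\omega)\,d\omega\le\int\tilde g^*h_0 .$$
Let $\epsilon\to0$ and insert the result in (13). For (2), average over characteristics instead of over $j$. ∎

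Bounding $\tilde g^*$ by its supremum in (12) gives
$$K\Big(1-\frac\pi2K\|\tilde g\|_\infty\Big)\bar r^2\le\bar\sigma+\frac{2\log2}T.\tag{14}$$

### Proof of Theorem 3

**(a)** Take all $\sigma_j=\sigma$. By the law of large numbers and Scheffé's lemma, $\tilde g\to P_\sigma*g$ in $L^1$ almost surely. Rearrangement is an $L^1$ contraction, and $g^*=g$. Let $N,T\to\infty$ in (12), and then let $\sigma\to0$ along a sequence. Every limit point $r$ of $\bar r_{N,T}$ then satisfies (3) with "$\le$" in place of "$=$".

The opposite strict inequality holds at $r=1$. By continuity and the definition of $r_\infty$, it holds on all of $(r_\infty,1]$. Hence $r\le r_\infty$.

**(c)** Let $\sigma\to0$ in (14) to get the integral bound. Since $|\dot\theta|\le|\omega|+K$, the function $r$ is uniformly continuous, so $r\to0$. Lemma 2(b) gives the weak convergence.

**(b) Lower bound.** The vector field of (1) has divergence $-K(N|r_N|^2-1)$. The Jacobian $J_n$ of the time-$n$ map has mean one on the torus. By Markov's inequality and the Borel–Cantelli lemma, for almost every initial point, $J_n\le n^2$ for all large $n$. Thus
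$$\int_0^n(N|r_N|^2-1)\,dt\ge-\frac2K\log n ,$$
which gives the lower bound.

**(b) Upper bound.** Let $G=\|g\|_\infty$, and fix $\epsilon>0$ with $\frac\pi2K(1+\epsilon)^3G<1$. By (14), it suffices to choose the $\sigma_j$, as functions of the frequencies, so that
$$\|\tilde g\|_\infty\le(1+\epsilon)^3G,\qquad\mathbb E\bar\sigma=O(1/N).$$
We give larger widths to frequencies in crowded regions.

Choose $s>0$ with $e^s-1\le(1+\epsilon)s$, and an integer $b\ge1$ with $e^{-sb}\le\frac18$. Choose $L$ so large that $b_0=\lceil(1+\epsilon)GL\rceil$ satisfies $b_0+b\le(1+\epsilon)^2GL$.

At stage $n=0,1,\dots$, use the dyadic partition of $\mathbb R$ into intervals of length $\ell_n=2^nL/N$. In each interval, select as many previously unselected frequencies as possible, up to $b_0$ at stage $0$ and up to $b$ at later stages. Give them the width $\sigma_j=\ell_n/\epsilon$. Every frequency is eventually selected.

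For a partition into intervals $I$ of length $\ell$, we have $\sum_I\sup_IP_\sigma\le\frac1\ell+\frac2{\pi\sigma}$. Hence
$$\|\tilde g\|_\infty\le\frac{1+\epsilon}L\Big(b_0+b\sum_{n\ge1}2^{-n}\Big)\le(1+\epsilon)^3G .$$

Let $Y_I$ be the number of frequencies left in $I$ after its stage, and put $m_I=\mathbb Ee^{sY_I}-1$. We use the inequality
$$e^{s(Y-c)_+}-1\le e^{-sc}(e^{sY}-1)\qquad(Y,c\ge0).$$
At stage $0$, put $a_I=(e^s-1)N\int_Ig$, so that $a_I\le sb_0$. Then
$$m_I\le e^{-sb_0}(e^{a_I}-1)\le\min(1,a_I).$$

At later stages, $Y_I=(Y_{I'}+Y_{I''}-b)_+$, where $I'$ and $I''$ are the halves of $I$. Nondecreasing functions of disjoint sets of multinomial counts are negatively correlated [JP]. By induction,
$$m_I\le\tfrac18(m_{I'}+m_{I''}+m_{I'}m_{I''})\le\tfrac14(m_{I'}+m_{I''})\le1 .$$
Since $s\,\mathbb EY_I\le m_I$, the expected number of frequencies left after stage $n$ is at most $(1+\epsilon)4^{-n}N$. Therefore
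$$\mathbb E\bar\sigma\le\frac L{\epsilon N}\Big(1+(1+\epsilon)\sum_{n\ge0}2^{n+1}4^{-n}\Big)=O(1/N).\qquad∎$$
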